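# Gross's Shimura varieties of rank three are not moduli spaces of Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Gross attached a variation of Hodge structure of Calabi–Yau type to every tube domain and asked for geometric realizations. We prove that no irreducible Shimura variety of rank three carrying such a variation is a moduli space of Calabi–Yau threefolds with canonical singularities. This includes the types $Sp(6)$, $SU(3,3)$, $SO^*(12)$ and $E_7$. Nor is the variation the third cohomology of a generically smooth family of terminal Calabi–Yau threefolds over the Shimura variety. The main tool is a good reduction theorem for Calabi–Yau threefolds whose limit Hodge structure is simple. For families over an arbitrary open subset, we reduce the problem to excluding one explicitly described kind of degeneration.

## 1. Introduction

We work over $\mathbb C$. A *Calabi–Yau threefold* is a projective threefold $X$ with canonical singularities, $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$. Then $H^2(\mathcal O_X)=0$ as well. We write $\mathrm{Def}(X)$ for its Kuranishi space.

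Gross [BG] constructed a real variation of Hodge structure with Hodge numbers $(1,h,h,1)$ on each tube domain $D$ of rank three, where $h=\dim D$. In the reducible case one takes the tensor product over the factors.

| group | $SL_2(\mathbb R)^3$ | $Sp(6,\mathbb R)$ | $SU(3,3)$ | $Spin^*(12)$ | $E_{7(-25)}$ |
|---|---|---|---|---|---|
| representation | $2\otimes2\otimes2$ | $\Lambda^3_0$ | $\Lambda^3$ | half-spin | $56$ |
| $h$ | 3 | 6 | 9 | 15 | 27 |

Let $G$ be an almost $\mathbb Q$-simple group with a rational representation $V$ whose real form appears in the table, up to isogeny. Let $\Gamma\subset G(\mathbb Q)$ be a torsion-free arithmetic group acting on $D$. We obtain a polarized $\mathbb Q$-variation $\mathbb V$ on $S=\Gamma\backslash D$, and call $(S,\mathbb V)$ a **Gross datum**. Simplicity over $\mathbb Q$ matters only in the first column, where it allows Hilbert modular threefolds and excludes products.

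The question is whether $S$ can be a moduli space of Calabi–Yau threefolds, in the way that orthogonal Shimura varieties are moduli spaces of K3 surfaces with canonical singularities.

### Previous results

The known negative results concern particular families. Gerkmann, Sheng and Zuo [GSZ], and later the same authors with van Straten [GSvSZ], showed that double covers of $\mathbb P^3$ branched along eight planes do not realize the $SU(3,3)$ variation. They also showed that this family has Zariski dense monodromy. See [SYY] for earlier work, and Sheng–Xu–Zuo [SXZ] for hyperplane arrangements in all dimensions.

Friedman and Laza [FrL] classified the Hermitian variations of Calabi–Yau type, extending [BG, SZ]. Robles [Rob] characterized Gross's variations infinitesimally. For classical domains there are realizations inside the cohomology of abelian varieties [FrL, Zh]. Cecotti [Ce] formulated a dichotomy between symmetric and generic special geometries.

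Fang and Lu [FaL] showed that the moduli of smooth Calabi–Yau threefolds with $\chi>-24$ contain no complete curve. This rules out everywhere smooth families with $H^3=\mathbb V$ when $h\le 9$. It does not apply when there are singular fibres.

### New results

A **family over $S$** is a flat projective family $f:\mathcal X\to B$ of Calabi–Yau threefolds over an irreducible variety $B$, together with a proper, surjective, generically finite morphism $B\to S^\circ$. Here $S^\circ\subset S$ is open and its complement has codimension at least two. The family **realizes** $\mathbb V$ if, over a dense open subset of $B$, the pullback of $\mathbb V$ is a subvariation of the third cohomology of a fibrewise resolution.

**Theorem 1.** *Let $(S,\mathbb V)$ be a Gross datum, and let $f$ be a family over $S$ that realizes $\mathbb V$.*

*(a) The family is not closed under deformation: some fibre has arbitrarily small deformations that are not birational to any fibre of $f$.*

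*(b) If the general fibre is smooth with $b_3=2h+2$, then some fibre has a reducible Kuranishi space. In particular, some fibre has a singular point that is not an isolated complete intersection singularity, so the fibres cannot all be smooth or terminal.*

*(c) If $f$ is smooth, its fibres have Euler characteristic $\chi\le-36-4h$.*

A connected component of the moduli space of polarized Calabi–Yau threefolds has a finite cover that carries a family [Vi, §9.5]. This family is closed under deformation, because $H^2(\mathcal O)=0$. Thus (a) shows that **the period map never identifies a connected component of this moduli space with $S$, or with a finite cover or quotient of $S$.**

For a Calabi–Yau threefold $Z$ with resolution $\widetilde Z$, we use two invariants.

- $T(Z)\subset H^3(\widetilde Z,\mathbb Q)$ is the smallest Hodge substructure containing $H^{3,0}$. It is simple.
- $\rho^+(Z)$ is the Picard number of a $\mathbb Q$-factorial terminalization of $Z$.

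Both are birational invariants. For the second, this holds because birational minimal models are isomorphic in codimension one.

Let $X_0$ be a Calabi–Yau threefold that is a flat limit of deformations of a smooth Calabi–Yau threefold $X$. Call $X_0$ an **anomalous degeneration** of $X$ if
$$\dim T(X_0)=b_3(X)\qquad\text{and}\qquad \rho^+(X_0)>h^{1,1}(X).$$
So new divisors appear although no part of $H^3$ is lost. We will show that $\mathrm{Def}(X_0)$ is then reducible.

**Theorem 2 (good reduction).** *Let $C$ be a smooth curve. Consider a smooth projective family of Calabi–Yau threefolds over a dense open subset of $C$, whose variation $H^3$ extends to a variation $\mathbb H$ on $C$. After a finite base change, the generic fibre extends to a flat projective family $\mathcal Y\to C$ of Calabi–Yau threefolds with the following property. If $\mathbb H_c$ is a simple rational Hodge structure, then $Y_c$ is either smooth or anomalous.*

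Unlike the case of K3 surfaces, trivial monodromy alone does not give a smooth filling [CvS].

**Theorem 3.** *Let $X$ be a smooth Calabi–Yau threefold with $h=h^{2,1}(X)\ge1$ that has no anomalous degeneration. Let $\mathfrak g$ be the Lie algebra of the algebraic monodromy group of a complete family containing $X$. Then one of the following holds.*

*(i) $\mathfrak g=\mathfrak{sp}_{2h+2}$.*

*(ii) $\mathfrak g_{\mathbb R}\cong\mathfrak{su}(1,h)$, and the period domain of the family is a ball.*

*(iii) $\mathfrak g$ is a product over $\mathbb Q$ of forms of $\mathfrak{sl}_2(\mathbb R)$ and $\mathfrak{so}(2,h-1)$.*

Types (ii) and (iii) occur in the examples of Rohde, Garbagnati–van Geemen, Borcea and Voisin; see [GvG, FrL].

**What is not proved.** I know no anomalous degeneration, but I have not proved that none exists. Hence realization over an *arbitrary* Zariski open subset of $S$, which is the notion of modularity in [GSZ], is not excluded unconditionally. Proposition 6.1 shows that it would force such a degeneration. The existence of $E_7$ motives in other varieties is not addressed.

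The proof has three steps. Riemann–Roch forces a singular fibre over every complete curve in $S$ (§2). There are complete curves along which $\mathbb V$ is simple at every point (§3). Over such a curve, Theorem 2 shows that every singular fibre is anomalous (§§4–5).

## 2. The degree obstruction

The following identity is the topological form of the genus one anomaly equation of Bershadsky–Cecotti–Ooguri–Vafa; see [FaL, EFM].

**Lemma 2.1.** *Let $f:\mathcal Y\to C$ be a smooth projective family of $n$-folds with trivial canonical bundle over a smooth projective curve. Put $\mathcal H^{p,q}=R^qf_*\Omega^p_{\mathcal Y/C}$ and $\lambda=\mathcal H^{n,0}$. Then*
$$\sum_{p,q}(-1)^{p+q}\,p\,\deg\mathcal H^{p,q}=\frac{\chi}{12}\deg\lambda .$$

*Proof.* Let $x_i$ be the Chern roots of the relative tangent bundle. Differentiate $\sum_p(-y)^p\mathrm{ch}(\Omega^p)=\prod_i(1-ye^{-x_i})$ at $y=1$ and multiply by the Todd class. This gives
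$$\sum_p(-1)^pp\,\mathrm{ch}(\Omega^p)\,\mathrm{Td}=-c_n\sum_i\frac1{e^{x_i}-1}=-c_{n-1}+\frac n2c_n-\frac1{12}c_1c_n+\cdots .$$
Since $c_1=-f^*c_1(\lambda)$, the claim follows from Grothendieck–Riemann–Roch. ∎

For Gross's variation of weight $n$ on an irreducible tube domain of rank $n$, we have in rational cohomology
$$c_1(\mathbb V^{p,q})=\frac{p-q}{n}\,h^{p,q}\,c_1(\lambda).\tag{1}$$
Indeed, $\det\mathbb V^{p,q}$ comes from a character of the maximal compact subgroup. Such a character is determined by its restriction to the central circle, and this circle acts on $V^{p,q}$ with weight $p-q$.

Formula (1) also holds for $SL_2(\mathbb R)^3$. There $\lambda=\lambda_1\lambda_2\lambda_3$ and $\mathbb V^{2,1}=\bigoplus_i\lambda\lambda_i^{-2}$. In all cases $\lambda$ has positive degree on complete curves in $S$.

**Proposition 2.2.** *Let $(S,\mathbb V)$ be a Gross datum and $\varphi:C\to S$ a nonconstant map from a smooth projective curve. Let $f:\mathcal Y\to C$ be a smooth projective family of Calabi–Yau threefolds with $R^3f_*\mathbb Q=\varphi^*\mathbb V\oplus\mathbb W$. Then $\chi\le-36-4h$, and $\mathbb W\ne0$.*

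*Proof.* The bundles $\mathcal H^{p,p}$ are flat, and $\mathcal H^{1,2}$ is dual to $\mathcal H^{2,1}$. So Lemma 2.1 reads
$$3\deg\lambda+\deg\mathcal H^{2,1}=-\frac{\chi}{12}\deg\lambda .$$
The variation $\mathbb W$ is a Tate twist of a variation of weight one, so $\deg\mathbb W^{2,1}\ge0$ by Griffiths' semipositivity. By (1), $\deg\mathcal H^{2,1}\ge\frac h3\deg\lambda$, and the inequality follows. If $\mathbb W=0$, then $\chi=2(h^{1,1}-h)>-2h$, which contradicts it. ∎

## 3. Simplicity in codimension one

**Lemma 3.1.** *For a Gross datum, the set of $s\in S$ where $\mathbb V_s$ is not simple is a countable union of subvarieties of codimension at least two.*

*Proof.* This set is a countable union of algebraic subvarieties by [CDK]. Along a local branch $Z$ of one of them, there is a flat decomposition $V=T\oplus W$ into rational Hodge substructures with $V^{3,0}\subset T_{\mathbb C}$ and $W\neq0$.

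Fix a smooth point $z\in Z$ and a generator $\Omega$ of $V^{3,0}$. The Higgs field $\theta$ gives an isomorphism $T_zD\to V^{2,1}$, $v\mapsto\theta_v\Omega$. Choose $w\ne0$ with $\theta_w\Omega\in W^{2,1}$.

For $v\in T_zZ$, the operator $\theta_v$ preserves $T_{\mathbb C}$ and $W_{\mathbb C}$. Hence $w\notin T_zZ$, and
$$\theta_v^2\theta_w\Omega\in W^{0,3}=0 .$$
Let $N(v)=\theta_v^3\Omega$ be the Yukawa cubic. We have shown that the quadratic form $\partial_wN$ vanishes on $T_zZ$. Suppose that $Z$ has codimension at most one. Then $T_zZ$ is a hyperplane, so $\partial_wN$ has rank at most two.

*Case 1: $D$ is irreducible.* Then $N$ is the determinant on the complexified algebra of Hermitian $3\times3$ matrices over a real division algebra of dimension $a=1,2,4$ or $8$ [BG, FrL]. The vectors $w$ with $\operatorname{rank}\partial_wN\le2$ form a closed cone, stable under the complexified isotropy group. This group acts irreducibly on $T_zD$, so the cone contains a highest weight vector, and hence $e=\mathrm{diag}(1,0,0)$. But $\partial_eN$ is the determinant of Hermitian $2\times2$ matrices, which has rank $a+2\ge3$. This is a contradiction.

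*Case 2: $D$ is a product of three discs.* Then $N$ is a multiple of $x_1x_2x_3$. The rank condition gives $w_1w_2w_3=0$, say $w_3=0$. So $\partial_wN$ is a multiple of $x_3(w_1x_2+w_2x_1)$.

The hyperplane $x_3=0$ contains $w$, so $T_zZ$ is the other hyperplane. It therefore contains the third coordinate direction. Thus $W_{\mathbb C}$ is stable under a root vector of the third $\mathfrak{sl}_2$ and under its complex conjugate, hence under that whole factor. Since $W$ is rational and the Galois group permutes the three factors transitively, $W$ is stable under $G$. This contradicts the irreducibility of $V$. ∎

**Corollary 3.2.** *Let $U\to S$ be a dominant morphism of irreducible varieties, and let $S\setminus S^\circ$ have codimension at least two. Then there is a nonconstant map $\varphi:C\to S^\circ$ from a smooth projective curve which lifts to $U$ on a dense open subset of $C$, and such that $\mathbb V_{\varphi(c)}$ is simple for every $c\in C$.*

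*Proof.* The Baily–Borel boundary of $S$ has codimension at least two. A very general complete intersection curve in the compactification avoids the boundary, the set $S\setminus S^\circ$, and the subvarieties of Lemma 3.1. Its generic point lies in the image of $U$. Take a curve in $U$ that dominates it, and let $C$ be its smooth projective model. ∎

## 4. Terminalizations and their smoothings

We use the following known results.

**(F1)** Canonical singularities are rational and Du Bois. So $H^i(Z,\mathbb C)\to H^i(Z,\mathcal O_Z)$ is surjective for projective $Z$, and $h^i(\mathcal O)$ is constant in flat projective families of such varieties [KK].

**(F2)** A $\mathbb Q$-factorial terminal Calabi–Yau threefold $Y$ has isolated hypersurface singularities (Reid). It is smoothable, and $b_4(Y)=b_2(Y)$ [NS, Theorems 1.3 and 3.2].

**(F3)** Let $Y\to Z$ be a birational morphism of projective varieties with rational singularities. Then the Kuranishi family of $Y$ contracts to a deformation of $Z$ [KM, 11.4].

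**(F4)** If a Calabi–Yau threefold $Z$ has only isolated complete intersection singularities, then $\mathrm{Def}(Z)$ is smooth [Na].

**(F5)** Calabi–Yau threefolds have no nonzero vector fields [MG, §2]. Hence their Kuranishi families are universal, at the origin and at all nearby points.

We also use the Hodge index theorem in the following form. For $A$ ample, a Cartier divisor $L$ on a projective threefold is numerically trivial if and only if $LA^2=L^2A=0$. Consequently:

**(F6)** In a flat projective family of irreducible threefolds over a connected base, line bundles on the total space that are numerically independent on one fibre are so on every fibre.

**Lemma 4.1.** *Let $Y_t$ be a smoothing of a $\mathbb Q$-factorial terminal Calabi–Yau threefold $Y$, and let $\mu_y$ be the Milnor numbers of the singular points. Then*
$$b_3(Y_t)\ge\dim T(Y)+\sum_y\mu_y .$$

*Proof.* The Milnor fibres $F_y$ are bouquets of 3-spheres. So $b_2(Y)=b_2(Y_t)$, and there is an exact sequence
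$$0\to H^3(Y)\to H^3(Y_t)\to\bigoplus_yH^3(F_y)\to H^4(Y)\to H^4(Y_t)\to0 .$$
By (F2) and Poincaré duality on $Y_t$, we have $b_4(Y)=b_4(Y_t)$. Hence $b_3(Y_t)=b_3(Y)+\sum\mu_y$.

The image of $H^3(Y)$ in $H^3(\widetilde Y)$ is a Hodge substructure. By (F1) it surjects onto $H^3(\mathcal O_{\widetilde Y})$ after complexification, so it contains $T(Y)$. ∎

**Lemma 4.2.** *Let $Z$ be a Calabi–Yau threefold and $\mathcal N$ a neighbourhood of the origin in $\mathrm{Def}(Z)$. There is a smooth Calabi–Yau threefold $Z^+$ with*
$$h^{1,1}(Z^+)\ge\rho^+(Z),\qquad b_3(Z^+)\ge\dim T(Z),$$
*such that every sufficiently small deformation of $Z^+$ is birational to a fibre over $\mathcal N$.*

*Proof.* Let $Y\to Z$ be a $\mathbb Q$-factorial terminalization. Since $H^2(\mathcal O_Y)=0$, line bundles on $Y$ extend to its Kuranishi family, which is therefore projective. By (F2) this family has smooth fibres arbitrarily near the origin. Let $Z^+$ be one of them. The two inequalities follow from (F6) and Lemma 4.1.

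By openness of versality, all small deformations of $Z^+$ occur in the Kuranishi family of $Y$. By (F3) they map birationally onto small deformations of $Z$. ∎

**Lemma 4.3.** *Let $Z$ be a smooth Calabi–Yau threefold, and let $g$ be a projective family over a second countable complex space of dimension $d$. If every small deformation of $Z$ is birational to a fibre of $g$, then $h^{2,1}(Z)\le d$.*

*Proof.* Cover the relevant points of the base by countably many simply connected manifolds $B_i$ of dimension at most $d$, over which the fibres have simultaneous resolutions $\widetilde X_b$ with $p_g=1$. For each $i$ and each $\mathbb Q$-linear map $A:H^3(\widetilde X_b,\mathbb Q)\to H^3(Z,\mathbb Q)$, consider the holomorphic map
$$b\longmapsto A\,H^{3,0}(\widetilde X_b)\in\mathbb P H^3(Z,\mathbb C)$$
on the open set where it is defined. There are countably many such maps.

A birational map induces a rational map on cohomology that identifies the spaces $H^{3,0}$. So the images of these maps cover the period lines of all small deformations of $Z$. By unobstructedness and local Torelli, those lines form a manifold of dimension $h^{2,1}(Z)$. Hence $h^{2,1}(Z)\le d$. ∎

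**Proposition 4.4.** *If $X_0$ is an anomalous degeneration of $X$, then $\mathrm{Def}(X_0)$ is reducible. In particular, $X_0$ has a singular point that is not an isolated complete intersection singularity.*

*Proof.* Suppose $\mathrm{Def}(X_0)$ is irreducible, and choose an irreducible representative. The singular fibres lie over a proper analytic subset $\Sigma$. Its complement is connected, so all the smooth fibres are deformations of $X$. By (F5), $\dim\mathrm{Def}(X_0)=h^{2,1}(X)$. Hence $\dim\Sigma<h^{2,1}(X)$.

Lemma 4.2 gives a smooth threefold $X_0^+$ with
$$h^{1,1}(X_0^+)>h^{1,1}(X),\qquad h^{2,1}(X_0^+)\ge h^{2,1}(X).$$
Its small deformations are birational to fibres over $\mathrm{Def}(X_0)$. Birational smooth Calabi–Yau threefolds have the same $h^{1,1}$, so all these fibres lie over $\Sigma$. This contradicts Lemma 4.3. The last assertion follows from (F4). ∎

## 5. Proof of Theorem 2

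Let $r$ be the Hodge number $h^{1,1}$ of the smooth fibres. After a finite base change we may assume that the generic fibre carries $r$ numerically independent line bundles, and that it has a projective semistable model $\mathcal Y'\to C$.

Steps 1 and 2 are the standard construction of a limit with canonical singularities; compare [KLSV].

*Step 1: the distinguished component.* Fix $c\in C$, and let $E_i$ be the components of $Y'_c$. By the weight spectral sequence [St], the pure Hodge structure $\mathbb H_c$ is the middle cohomology of a complex of polarizable Hodge structures
$$\bigoplus H^1(E_{ij})(-1)\longrightarrow\bigoplus H^3(E_i)\oplus\bigoplus H^1(E_{ijk})(-1)\longrightarrow\bigoplus H^3(E_{ij}).$$
Only the terms $H^3(E_i)$ can have a $(3,0)$-part. So exactly one component $E$ has $p_g(E)>0$, and $p_g(E)=1$. The simple summand of $H^3(E)$ containing $H^{3,0}$ is isomorphic to the corresponding summand of $\mathbb H_c$.

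*Step 2: the minimal model.* By Fujino's semistable minimal model program [Fu], a sequence of flips and divisorial contractions over $C$ transforms $\mathcal Y'$ into a $\mathbb Q$-factorial projective family $\mathcal Y\to C$ with the same generic fibre. Moreover $K_{\mathcal Y}\sim_C0$, and every pair $(\mathcal Y,Y_c)$ is dlt.

The component $E$ is not uniruled, so it is not contracted. Its transform $\bar E$ is normal, and adjunction gives $K_{\bar E}+\mathrm{Diff}\sim_{\mathbb Q}0$ with $\mathrm{Diff}\ge0$. Since $p_g(E)>0$, we get $\mathrm{Diff}=0$. So $\bar E$ meets no other component, and $Y_c=\bar E$.

Thus $Y_c$ is klt with trivial canonical sheaf, hence canonical. By (F1) it is a Calabi–Yau threefold.

*Step 3: Picard numbers.* Since $\mathcal Y$ is $\mathbb Q$-factorial, multiples of the $r$ chosen line bundles extend to $\mathcal Y$. By (F6),
$$\rho^+(Y_c)\ge\rho(Y_c)\ge r .$$

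*Step 4: conclusion.* Suppose $\mathbb H_c$ is simple. By Step 1, $T(Y_c)\cong\mathbb H_c$, so $\dim T(Y_c)=b_3(Y_t)$ for general $t$. If $\rho^+(Y_c)>r$, then $Y_c$ is anomalous.

Otherwise $\rho^+(Y_c)=\rho(Y_c)$. An ample class on a $\mathbb Q$-factorial terminalization of $Y_c$ is then pulled back from $Y_c$, so the terminalization is an isomorphism. Lemma 4.1 applies to the smoothing $\mathcal Y\to C$ and gives $\sum\mu_y=0$. Hence $Y_c$ is smooth. ∎

**Remark 5.1.** Let $\mathcal X\to C$ be any flat projective family of Calabi–Yau threefolds that is birational to $\mathcal Y$ over $C$. Then $X_c$ is birational to $Y_c$ for every $c$. Indeed, $\mathcal X$ is normal and its prime divisor $X_c$ is not ruled. Divisors that are exceptional over a smooth variety are ruled, so $X_c$ is birational to a component of $Y'_c$. By Step 1 this component is $E$.

## 6. Proof of Theorem 1

**Proposition 6.1.** *Let $(S,\mathbb V)$ be a Gross datum and $U\to S$ a dominant morphism of irreducible varieties. Suppose a smooth projective family of Calabi–Yau threefolds over $U$ has third cohomology isomorphic to the pullback of $\mathbb V$. Then, over a curve $C$ as in Corollary 3.2, the family $\mathcal Y\to C$ of Theorem 2 has an anomalous fibre.*

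*Proof.* The Hodge structure is simple at every point of $C$, and this persists under finite base change. By Theorem 2, every fibre is smooth or anomalous. By Proposition 2.2, the fibres are not all smooth. ∎

*Proof of (c).* Let $U\subset B$ be a dense open set on which $\mathbb V$ is a subvariation, and choose $C$ by Corollary 3.2. Since $B\to S^\circ$ is proper, the lift of $C$ to $U$ extends to a morphism $C\to B$. The splitting $\mathbb V\oplus\mathbb W$ extends from a dense open subset to all of $C$. Now apply Proposition 2.2.

*Proof of (b).* Shrink $U$ so that $f$ is smooth over it, and choose $C\to B$ in the same way. Proposition 6.1 gives an anomalous fibre $Y_c$. By Remark 5.1, the fibre $X_c$ of $f$ is birational to $Y_c$, so it is also an anomalous degeneration. Apply Proposition 4.4.

*Proof of (a).* Suppose that every sufficiently small deformation of every fibre of $f$ is birational to a fibre of $f$.

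We first find a smooth model of the generic fibre. For very general $b\in B$, the Hodge structure $\mathbb V_b$ is simple, so $\dim T(X_b)=2h+2$. Lemma 4.2 gives a smooth Calabi–Yau threefold $Z$ with $h^{2,1}(Z)\ge h$, all of whose small deformations are birational to fibres of $f$. Since $\dim B=h$, Lemma 4.3 gives $h^{2,1}(Z)=h$. The same lemma shows that these fibres cannot all lie over a countable union of proper subvarieties of $B$.

Choose a countable algebraically closed field $k$ over which $f$ is defined. By the last sentence, some deformation of $Z$ is birational to a fibre over a $k$-generic point of $B$. Spread out this threefold and the birational map. We obtain a dominant morphism $U\to B$ and a smooth projective family $\mathcal Y_U\to U$ of Calabi–Yau threefolds with $h^{2,1}=h$, fibrewise birational to the pullback of $f$.

After shrinking $U$, the birational map induces a morphism of variations from the pullback of $\mathbb V$ to the third cohomology of $\mathcal Y_U$. It is nonzero on $H^{3,0}$, so it is injective. Both sides have rank $2h+2$, so it is an isomorphism. Let $r$ be the Hodge number $h^{1,1}$ of the fibres of $\mathcal Y_U$, and let $B_0\subset B$ be a dense open subset of the image of $U$.

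As in (b), Proposition 6.1 and Remark 5.1 now give a fibre $X_c$ of $f$ with
$$\dim T(X_c)=2h+2,\qquad\rho^+(X_c)>r .$$
Apply Lemma 4.2 to $X_c$. We get a smooth Calabi–Yau threefold $X_c^+$ with $h^{2,1}\ge h$ and $h^{1,1}>r$, whose small deformations are birational to fibres of $f$.

Every fibre over $B_0$ has $\rho^+=r$. So these fibres all lie over $B\setminus B_0$, which has dimension less than $h$. This contradicts Lemma 4.3. ∎

## 7. Proof of Theorem 3

We first list the possible monodromy algebras. This part is essentially known: see [Ce] for the dichotomy and [FrL] for the Hermitian cases. We include a short argument.

Let $U$ be the smooth connected algebraic base of the family. Completeness means that the Kodaira–Spencer map is surjective. Put $V=H^3(X,\mathbb C)$, with symplectic form $Q$, and let $\Omega$ span $V^{3,0}$. In this section we complexify $\mathfrak g$ without changing notation.

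By the theorems of Deligne and André and the theorem of the fixed part [GGK, III.A], $\mathfrak g$ is semisimple and is a Hodge substructure of $\mathrm{End}\,V$. Moreover, the period map stays in one orbit of the corresponding real group. Completeness therefore gives
$$\mathfrak g^{-1,1}\Omega=V^{2,1}.$$

Let $M$ be the $\mathfrak g$-submodule generated by $\Omega$. The Hodge grading of $V$ is the sum of an element of $\mathfrak g^{0,0}$ and an operator commuting with $\mathfrak g$. The latter acts on $\Omega$, hence on $M$, by a scalar. So all submodules of $M$ are graded. Since $\dim V^{3,0}=1$, complete reducibility shows that $M$ is irreducible. Also $M\supset F^2V$.

*Case 1: $M\ne\overline M$.* Then $M\cap\overline M=0$, so $M=F^2V$. The algebra $\mathfrak g\subset\mathfrak{sl}(M)$ contains $\mathrm{Hom}(V^{3,0},V^{2,1})$ and its conjugate, and these generate $\mathfrak{sl}(M)$. This gives (ii).

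In the remaining cases $V=M$ is irreducible.

*Case 2: $\mathfrak g^{-3,3}\neq0$.* Then $\mathfrak g$ contains an operator of rank one. Such operators span an ideal. Write $V=V_1\otimes V_2$, with this ideal acting irreducibly on $V_1$. The existence of a rank one operator forces $\dim V_2=1$. An irreducible subalgebra of $\mathfrak{sp}(V)$ generated by rank one operators is all of $\mathfrak{sp}(V)$ [De, Lemma 5.11]. This gives (i).

*Case 3: $\mathfrak g^{-3,3}=0$.* For $\xi\in\mathfrak g^{-2,2}$ and $\theta\in\mathfrak g^{-1,1}$, we have
$$0=Q([\theta,\xi]\Omega,\Omega)=2Q(\theta\Omega,\xi\Omega).$$
Hence $\xi\Omega=0$, and then $\xi=0$ because $\xi\in\mathfrak{sp}(V)$. So $\mathfrak g$ is of Hermitian type.

Write $V=\bigotimes V_i$ over the simple factors of $\mathfrak g$. Each $V_i$ is self-dual and has a one-dimensional top Hodge piece. By [BG, SZ, FrL], the $i$-th factor belongs to a tube domain of some rank $r_i$, and $V_i$ is the $k_i$-th Cartan power of Gross's representation, with $\sum k_ir_i=3$. The possibilities are:

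- $\mathfrak{sl}_2$ acting on $\mathrm{Sym}^3$, which is (ii) with $h=1$;
- $\mathfrak{sl}_2\oplus\mathfrak{so}(2,h-1)$ with $h\ge2$;
- the four simple algebras in the table.

In the second case the decomposition can be chosen over $\mathbb Q$, giving (iii), unless $h=3$ and the Galois group permutes the three factors transitively.

So if none of (i)–(iii) holds, the monodromy group defines a Gross datum $(S,\mathbb V)$. After a finite étale cover of $U$, the period map $U\to S$ is algebraic by Borel's theorem, and dominant by completeness. By Proposition 6.1, $X$ has an anomalous degeneration, contrary to the hypothesis. ∎

## 8. Smooth families over other domains

The argument of §2 also applies to $E_6$ and to all odd ranks. In this section $S^\circ$ is the complement of a closed subset of codimension at least two in a smooth arithmetic quotient of $D$. It contains complete curves, as in Corollary 3.2.

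**Proposition 8.1.**

*(a) Let $D$ be an irreducible tube domain of odd rank $n\ge3$. No smooth projective family of $n$-folds with trivial canonical bundle over $S^\circ$ has total real cohomology equal to Gross's variation plus classes of type $(p,p)$.*

*(b) Let $D$ be the domain of type $E_6$. No smooth projective family of Calabi–Yau threefolds over $S^\circ$ has $H^3$ equal to the real variation of [SZ, FrL] with Hodge numbers $(1,26,26,1)$.*

*Proof.* (a) Let $R=\operatorname{rank}\mathbb V$ and $\sigma=R^{-1}\sum_p(p-n/2)^2h^{p,n-p}$. Lemma 2.1 and (1) give $\chi=-24\sigma R/n$.

For $Sp(2n)$, $SU(n,n)$ and $SO^*(4n)$, the Hodge numbers are respectively
$$\tbinom np^2-\tbinom n{p-1}\tbinom n{p+1},\qquad\tbinom np^2,\qquad\tbinom{2n}{2p}.$$
The corresponding values of $\sigma$ are
$$\frac{n(n+2)}{4(2n+1)},\qquad\frac{n^2}{4(2n-1)},\qquad\frac n8 .$$
For $E_7$ we have $\sigma=9/28$. In every case $\sigma>n/24$, so $\chi<-R$. But the hypothesis on the cohomology gives $\chi>-R$.

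(b) The complexified variation is $\mathbb V_+\oplus\overline{\mathbb V}_+$, where $\mathbb V_+$ has Hodge numbers $(1,16,10,0)$. The central circle acts on these three pieces with weights proportional to $4,1,-2$. Their degrees on a complete curve are therefore $\deg\lambda$, $4\deg\lambda$ and $-5\deg\lambda$. So $\deg\mathbb V^{2,1}=9\deg\lambda$, and Lemma 2.1 gives $\chi=-144$. But $\chi=2(h^{1,1}-26)>-52$. ∎
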